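\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title[The Laplacian flow with small torsion]{Convergence of the Laplacian flow from closed $G_2$-structures with small torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Laplacian flow on a compact $7$-manifold exists for all time and converges to a torsion-free $G_2$-structure whenever its initial value satisfies two scale-invariant smallness conditions, one in $C^0$ and one in $L^2$. The constant is absolute, and no torsion-free structure is assumed to exist. This answers a question of Lotay and Wei and gives a flow proof of Joyce's existence theorem under weaker hypotheses. In particular, the flow converges from the approximate solutions of Joyce, Kovalev and Joyce--Karigiannis. We also prove the dynamical stability of complete $G_2$-manifolds of bounded geometry.
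\end{abstract}

\maketitle

\section{Introduction}

Bryant \cite{Bry06} proposed to find torsion-free $G_2$-structures on a $7$-manifold $M$ by deforming a closed $G_2$-structure $\varphi_0$ along the Laplacian flow
\begin{equation}\label{flow}
\left\{\begin{array}{rl}
\partial_t\varphi(t)&=\Delta_{\varphi(t)}\varphi(t),\\
d\varphi(t)&=0,\\
\varphi(0)&=\varphi_0,
\end{array}\right.
\end{equation}
where $\Delta_\varphi$ is the Hodge Laplacian of the metric $g_\varphi$ determined by $\varphi$. When $M$ is compact, the flow increases Hitchin's functional $\cH(\varphi)=\Vol(M,g_\varphi)$, whose critical points in a cohomology class are the torsion-free structures \cite{Hit00}.

Bryant and Xu \cite{BX11} established short-time existence and uniqueness, and Lotay and Wei \cite{LW17} showed that a solution continues while its curvature is bounded. Convergence is known for several dimensional reductions, see for example \cite{LaL21,PS24}. Without symmetry, Lotay and Wei \cite{LW19} proved convergence when $\varphi_0$ is $C^9$-close to a given cohomologous torsion-free structure. Li and Li \cite{LL26} recently replaced $C^9$ by $C^0$.

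These stability theorems start from a torsion-free structure, whereas the purpose of the flow is to produce one. The known compact manifolds with holonomy $G_2$ come from gluing constructions \cite{Joy96,Joy00,Kov03,CHNP15,JK21}, for which the basic tool is Joyce's existence theorem \cite[Theorem 11.6.1]{Joy00}. In the form given in \cite[Section 2.3]{JK21}, it says the following. Fix $a,K>0$. Let $\varphi$ be a closed $G_2$-structure on a compact manifold, let $\Psi$ be a closed $4$-form, and suppose that $\chi=\Psi-\ast_\varphi\varphi$ satisfies
\begin{gather}
|\Rm|\le Ks^{-2},\qquad \operatorname{inj}\ge s/K,\label{J1}\\
\|\chi\|_{L^2}\le Ks^{\frac72+a},\qquad \|\chi\|_{C^0}\le Ks^{a},\qquad \|d\chi\|_{L^{14}}\le Ks^{-\frac12+a}.\label{J2}
\end{gather}
If $s$ is small in terms of $a$ and $K$, then $[\varphi]$ contains a torsion-free structure.

Combining Joyce's theorem with stability gives the small torsion corollaries in \cite{LW19,LL26}. There the required smallness depends on $\varphi_0$ in an uncontrolled way. So it cannot be checked for a gluing family, whose curvature or diameter blows up as the torsion tends to zero. Lotay and Wei \cite[Section 1]{LW19} raised the following problem.
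\begin{quote}
{\bf Question:} {\it Can convergence from small torsion be proved directly by the Laplacian flow, under optimal conditions and without Joyce's theorem?}
\end{quote}

In this paper we give such a proof. For a closed $G_2$-structure $\varphi$ and a metric $g$, put
\[
\cE(\varphi)=\inf_{\Psi\in\Omega^4(M),\ d\Psi=0}\|\Psi-\ast_\varphi\varphi\|^2_{L^2(g_\varphi)},\qquad
v_r(g)=\inf_{x\in M}\Vol_gB_g(x,r).
\]
Equivalently, $\cE(\varphi)$ is the least value of $\|\gamma\|^2_{L^2}$ among $3$-forms with $d^\ast_\varphi\gamma=d^\ast_\varphi\varphi$. Both $\cE$ and $v_r$ scale like volumes.

\begin{theorem}\label{main}
For every $\eta>0$ there are $\varepsilon,C>0$, depending only on $\eta$, with the following property. Let $M$ be a compact $7$-manifold. Let $\bar\varphi$ be a $G_2$-structure on $M$, not necessarily closed, whose metric $\bar g$ satisfies $|\Rm(\bar g)|\le r^{-2}$ and $|\nabla^{\bar g}\bar\varphi|\le r^{-1}$ for some $r>0$. If $\varphi_0$ is a closed $G_2$-structure with
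\begin{equation}\label{hyp}
\|\varphi_0-\bar\varphi\|_{C^0(\bar g)}\le\varepsilon,\qquad \cE(\varphi_0)\le\varepsilon\,v_r(\bar g),
\end{equation}
then the Laplacian flow \eqref{flow} exists for all $t\ge0$ and converges exponentially in every $C^k$ to a torsion-free $G_2$-structure $\varphi_\infty\in[\varphi_0]$. Moreover
\[
\cH(\varphi_\infty)\le\cH(\varphi_0)+C\cE(\varphi_0),\qquad \|\sigma^\ast\varphi_\infty-\varphi_0\|_{C^0(\bar g)}\le\eta
\]
for some diffeomorphism $\sigma$ isotopic to the identity.
\end{theorem}

No bound on any derivative of $\varphi_0$ is assumed. The constants are independent of $M$ and of its diameter, injectivity radius and spectrum. Taking $\bar\varphi=\varphi_0$ gives an intrinsic criterion.

\begin{corollary}\label{intrinsic}
There is an absolute constant $\varepsilon>0$ such that the Laplacian flow on a compact $7$-manifold exists for all time and converges to a torsion-free $G_2$-structure whenever, for some $r>0$,
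\[
|\Rm(g_{\varphi_0})|\le r^{-2}\qquad\text{and}\qquad\cE(\varphi_0)\le\varepsilon\,v_r(g_{\varphi_0}).
\]
\end{corollary}

Conversely, a flow that converges smoothly to a torsion-free structure satisfies this criterion at all large times. The criterion also contains the existence statement of Joyce's theorem.

\begin{corollary}\label{joyce}
For every $K>0$ there is $\kappa>0$ such that \eqref{J1} and the single bound $\|\chi\|_{L^2}\le\kappa s^{7/2}$ imply that the Laplacian flow from $\varphi$ exists for all time and converges to a torsion-free $G_2$-structure. In particular, this holds for the closed $G_2$-structures of Joyce \cite{Joy96,Joy00} and Joyce--Karigiannis \cite{JK21} when the gluing parameter is small, and for those on twisted connected sums \cite{Kov03,CHNP15} when the neck is long.
\end{corollary}

So the last two conditions in \eqref{J2} can be dropped, and the first is needed only at the critical exponent. Corollary \ref{joyce} is false for large $\kappa$, and $\cE$ cannot be replaced by the $C^k$ or $L^2$ norms of the torsion; see Remark \ref{sharp}.

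The method also gives a stability theorem with an absolute constant, which does not require compactness.

\begin{theorem}\label{stable}
There is an absolute constant $\varepsilon>0$ with the following property. Let $\bar\varphi$ be a complete torsion-free $G_2$-structure with $|\Rm(\bar g)|\le r^{-2}$ and $v_r(\bar g)>0$. Let $\beta$ be a compactly supported $2$-form with
\[
\|d\beta\|_{C^0}\le\varepsilon,\qquad\|d\beta\|_{L^2}^2\le\varepsilon\,v_r(\bar g).
\]
Then \eqref{flow} has a solution on $[0,\infty)$ with $\varphi_0=\bar\varphi+d\beta$. After pulling back by a smooth family of diffeomorphisms, it converges to $\bar\varphi$ in $L^2$ and in every $C^k$. If $M$ is compact, $\varphi(t)$ itself converges to a point of ${\rm Diff}^0(M)\cdot\bar\varphi$.
\end{theorem}

For compact $M$ this is an effective form of the theorems of \cite{LW19,LL26}. The noncompact case includes the Bryant--Salamon manifolds \cite{BS89}. It is analogous to the $L^2\cap L^\infty$ stability theorem of Deruelle and Kr\"oncke \cite{DK21} for the Ricci flow on ALE spaces.

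The main difficulty is the absence of a uniform spectral gap, so that linear decay cannot absorb the error terms. We add two quadratic terms to $-3\cH$ and obtain a functional whose integrand is uniformly convex. This functional is monotone, with no error term, along a suitable DeTurck modification of \eqref{flow}. The decomposition behind it is modelled on Joyce's elliptic argument \cite[Section 10.3]{Joy00}, and the modification plays the role of the one in \cite{BX11}. We do not use Joyce's existence theorem or the stability theorems above.

The paper is organized as follows. Section \ref{sec2} collects facts on $G_2$-structures and normalizes the reference structure. Section \ref{sec3} introduces the convex functional and the modified flow. Section \ref{sec4} contains the local estimates and controls $\cE$ while the flow smooths the initial value. The results above are proved in Section \ref{sec5}.

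\section{$G_2$-structures}\label{sec2}

We use the conventions of \cite{Bry06}, and all forms are smooth. A $G_2$-structure is a $3$-form $\varphi$ that is pointwise linearly equivalent to
\[
\phi=e^{123}+e^{145}+e^{167}+e^{246}-e^{257}-e^{347}-e^{356}.
\]
It determines a metric $g_\varphi$, a volume form $\vol(\varphi)$ and a $4$-form $\psi=\Theta(\varphi)=\ast_\varphi\varphi$. There are orthogonal splittings $\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{14}$ and $\Lambda^3=\Lambda^3_1\oplus\Lambda^3_7\oplus\Lambda^3_{27}$, with projections $\pi_l$, where
\[
\Lambda^2_7=\{X\lrcorner\varphi\},\qquad\Lambda^3_1=\mathbb R\varphi,\qquad\Lambda^3_7=\{\ast_\varphi(X^\flat\wedge\varphi)\}.
\]
On $k$-forms, $\ast_\varphi^2=1$ and $d_\varphi^\ast=(-1)^k\ast_\varphi d\,\ast_\varphi$. For a vector $X$ and a $2$-form $\omega$,
\begin{equation}\label{alg}
\begin{gathered}
\ast_\varphi(\omega\wedge\varphi)=2\pi_7\omega-\pi_{14}\omega,\qquad
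\ast_\varphi(X^\flat\wedge\psi)=X\lrcorner\varphi,\\
(\ast_\varphi(\omega\wedge\psi))^\sharp\lrcorner\varphi=3\pi_7\omega,\\
|\varphi|^2=7,\qquad|X\lrcorner\varphi|^2=3|X|^2,\qquad|X^\flat\wedge\varphi|^2=4|X|^2 .
\end{gathered}
\end{equation}
The derivatives of $\vol$ and $\Theta$ at $\varphi$ are (see \cite{Hit00} and \cite[Proposition 10.3.5]{Joy00})
\begin{equation}\label{lin}
D\vol(w)=\tfrac13w\wedge\psi,\qquad D\Theta(w)=\ast_\varphi\left(\tfrac43\pi_1+\pi_7-\pi_{27}\right)w .
\end{equation}

We write $\tau=d^\ast_\varphi\varphi=-\ast_\varphi d\psi$. Suppose that $\varphi$ is closed. Then by \cite{Bry06}, $\tau\in\Omega^2_{14}$, the norm $|\nabla\varphi|$ is a constant multiple of $|\tau|$, and the scalar curvature is $-\frac12|\tau|^2$. Also $\Delta_\varphi\varphi=d\tau$ and $d\tau-\frac17|\tau|^2\varphi\in\Omega^3_{27}$. Since $d_\varphi^\ast\psi=0$, it follows from \eqref{lin} that along \eqref{flow}
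\begin{equation}\label{psi}
\partial_t\psi=-\Delta_\varphi\psi+\tfrac13|\tau|^2\psi,\qquad\partial_t\vol(\varphi)=\tfrac13|\tau|^2\vol(\varphi).
\end{equation}

From now on $\bar\varphi$ is a reference $G_2$-structure and $\bar\psi=\Theta(\bar\varphi)$. Unless they carry the subscript $\varphi$, all norms and the symbols $\ast,\nabla,d^\ast,\Delta,\pi_l,\sharp$ refer to $\bar\varphi$. We write $\triangle=\operatorname{tr}\nabla^2$, $\|\cdot\|=\|\cdot\|_{L^2(M)}$ and $v=v_1(\bar g)$. The manifold $M$ is compact, except in the proof of Theorem \ref{stable}.

Let $\delta_0>0$ be a small absolute constant, to be decreased finitely many times. We call $\bar\varphi$ \emph{regular} if for each $x\in M$ there is an immersion $\iota_x:B_3\to M$ of the Euclidean $7$-ball of radius $3$, with $\iota_x(0)=x$ and
\[
\|\iota_x^\ast\bar\varphi-\phi\|_{C^{10}(B_3)}\le\delta_0,
\]
such that each higher derivative of $\iota_x^\ast\bar\varphi$ is bounded independently of $x$. The maps $\iota_x$ need not be injective.

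\begin{lemma}\label{smooth}
For each small $\varepsilon'>0$ there is $c\in(0,1)$, depending only on $\varepsilon'$, with the following property. If $|\Rm(\bar g)|\le r^{-2}$ and $|\nabla\bar\varphi|\le r^{-1}$, then there is a $G_2$-structure $\varphi'$ such that $|\varphi'-\bar\varphi|\le\varepsilon'$, the structure $(cr)^{-3}\varphi'$ is regular, and $v_{cr}(g_{\varphi'})\ge c^8v_r(\bar g)$.
\end{lemma}

\begin{proof}
Scale so that $r=1$. Abresch's smoothing theorem \cite[Theorem 1.12]{CFG92} gives a metric $\tilde g$ with $\frac12\bar g\le\tilde g\le2\bar g$, $|\tilde\nabla-\nabla|\le C$ and $|\tilde\nabla^k\Rm(\tilde g)|\le C_k$, where the constants are absolute. On a ball of definite radius in $T_xM$, the exponential map of $\tilde g$ is an immersion, and the pulled-back metric has bounded derivatives of all orders.

Mollify $\bar\varphi$ at a scale $s$, using this exponential map and radial parallel transport. The result $\varphi'$ satisfies $|\varphi'-\bar\varphi|\le Cs$ and $|\tilde\nabla^k\varphi'|\le C_k(s)$. Fix $s$ with $Cs\le\varepsilon'$. To obtain $\iota_x$, compose the exponential map with a linear map identifying $\phi$ with $\varphi'(x)$ and with the dilation by a small $c$. The Bishop--Gromov inequality gives $v_c(g_{\varphi'})\ge C^{-1}c^7v_1(\bar g)$, which proves the last claim for small $c$.
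\end{proof}

The next counting argument goes back to \cite{CGT82}.

\begin{lemma}\label{count}
If $\bar\varphi$ is regular, then $\int_{B_1}|\iota_x^\ast\omega|^2\le Cv^{-1}\|\omega\|^2$ for every form $\omega$, with $C$ absolute.
\end{lemma}

\begin{proof}
Suppose that $y\in M$ has $n$ preimages in $B_1$. A path of length less than $1$ starting at $y$ lifts to $B_3$ from each of them, and the lifts have distinct endpoints. So every point of $B(y,1)$ has at least $n$ preimages in $B_3$. Hence $nv\le\Vol(B_3,\iota_x^\ast\bar g)\le C$, and the lemma follows by a change of variables.
\end{proof}

\section{A convex functional}\label{sec3}

Let $0<\delta\le\delta_0$. Fix a $3$-form $\Phi$ and a $4$-form $\Psi$, and consider $3$-forms $\varphi=\Phi+u$. We assume throughout this section that
\begin{equation}\label{close}
|\Phi-\bar\varphi|\le\delta,\qquad|\Psi-\bar\psi|\le\delta,\qquad|\varphi-\bar\varphi|\le\delta .
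\end{equation}
The forms $u$ allowed by \eqref{close} form a convex set containing $0$. All constants in this section are absolute.

With $\psi=\Theta(\varphi)$, define a function, a $1$-form and a $4$-form by
\[
f=\tfrac13\ast(u\wedge\Psi),\qquad\alpha=\tfrac12\ast(\Phi\wedge u),\qquad N(u)=\Psi-\psi+f\Psi+\alpha\wedge\Phi .
\]
Our functional is
\begin{equation}\label{F}
\cF(u)=\int_M\Big(3\vol(\Phi)-3\vol(\Phi+u)+u\wedge\Psi+\big(\tfrac32f^2+|\alpha|^2\big)\vol(\bar\varphi)\Big).
\end{equation}

\begin{lemma}\label{convex}
We have $D\cF_u(w)=\int_Mw\wedge N(u)$ and $|DN_u(w)-\ast w|\le C\delta|w|$. Consequently
\begin{equation}\label{conv}
\tfrac14\|u'-u\|^2\le\cF(u')-\cF(u)-\int_M(u'-u)\wedge N(u)\le\|u'-u\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{lin}, the derivative of the integrand of \eqref{F} in the direction $w$ is
\[
-w\wedge\psi+w\wedge\Psi+f\,w\wedge\Psi+\alpha\wedge\Phi\wedge w=w\wedge N(u).
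\]
Suppose first that $\Phi=\bar\varphi$ and $\Psi=\bar\psi$. Then $f\bar\psi=\frac73\ast\pi_1u$. If $\ast\pi_7u=X^\flat\wedge\bar\varphi$, then for every $1$-form $\lambda$,
\[
2\langle\lambda,\alpha\rangle=\ast(\lambda\wedge\bar\varphi\wedge u)=\langle\lambda\wedge\bar\varphi,\ast u\rangle=4\langle\lambda,X^\flat\rangle .
\]
Hence $\alpha\wedge\bar\varphi=2\ast\pi_7u$. By \eqref{lin},
\[
DN_0=\ast\left(-\tfrac43\pi_1-\pi_7+\pi_{27}+\tfrac73\pi_1+2\pi_7\right)=\ast .
\]
In general $DN_u$ is a fixed smooth pointwise function of $(\Phi,\Psi,u)$, so it differs from $\ast$ by $O(\delta)$. The Hessian of the integrand therefore lies between $\frac12$ and $2$, and Taylor's formula gives \eqref{conv}.
\end{proof}

Next define a vector field and a $2$-form by
\[
V=\big(df+\ast(d\alpha\wedge\bar\psi)\big)^\sharp,\qquad\xi=\tau+V\lrcorner\varphi-d\alpha .
\]
For closed $\varphi$, the \emph{modified flow} of the pair $(\Phi,\Psi)$ is
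\begin{equation}\label{mod}
\partial_t\varphi=d\xi=\Delta_\varphi\varphi+\mathcal L_V\varphi .
\end{equation}
If $\partial_t\sigma_t=-V\circ\sigma_t$ and $\sigma_0={\rm id}$, then $\sigma_t^\ast\varphi(t)$ solves \eqref{flow}.

By \eqref{alg},
\begin{equation}\label{Vid}
V\lrcorner\bar\varphi-d\alpha=\nabla f\lrcorner\bar\varphi+2\pi_7d\alpha-\pi_{14}d\alpha=\ast(df\wedge\bar\psi+d\alpha\wedge\bar\varphi).
\end{equation}
Since $d\psi=-\ast_\varphi\tau$, it follows that
\begin{equation}\label{key}
\big|\xi-\ast(-d\psi+df\wedge\Psi+d\alpha\wedge\Phi)\big|\le C\delta\big(|\tau|+|df|+|d\alpha|\big).
\end{equation}
This pointwise inequality does not require any of the forms to be closed.

\begin{lemma}\label{coercive}
If $\Phi$, $\Psi$ and $\varphi$ are closed, then
\[
\|\tau\|+\|df\|+\|d\alpha\|\le C\|dN\|,\qquad\|\xi-\ast dN\|\le\tfrac12\|dN\| .
\]
In particular, $dN=0$ implies that $\varphi$ is torsion-free and $V=0$.
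\end{lemma}

\begin{proof}
Put $S^2=\|\tau\|^2+\|df\|^2+\|d\alpha\|^2$. Since $\Phi$ and $\Psi$ are closed,
\begin{equation}\label{dN}
dN=-d\psi+df\wedge\Psi+d\alpha\wedge\Phi .
\end{equation}
For the same reason, Stokes' theorem and \eqref{alg} give
\begin{align*}
0&=\int_Md\alpha\wedge df\wedge\Psi=\langle\pi_7d\alpha,\nabla f\lrcorner\bar\varphi\rangle_{L^2}+O(\delta S^2),\\
0&=\int_Md\alpha\wedge d\alpha\wedge\Phi=2\|\pi_7d\alpha\|^2-\|\pi_{14}d\alpha\|^2+O(\delta S^2).
\end{align*}
Since $\varphi$ is closed, $\tau$ has type $14$ with respect to $\varphi$, so $|\pi_7\tau|\le C\delta|\tau|$. By \eqref{Vid} and \eqref{dN}, the form $\pi_7\ast dN$ therefore differs from $\nabla f\lrcorner\bar\varphi+2\pi_7d\alpha$ by $O(\delta S)$ in $L^2$. The two identities above now yield
\[
\|\pi_7\ast dN\|^2=3\|df\|^2+\tfrac43\|d\alpha\|^2+O(\delta S^2).
\]
Also $\|\tau\|\le C(\|dN\|+\|df\|+\|d\alpha\|)$ by \eqref{dN}. Thus $S^2\le C\|dN\|^2+C\delta S^2$, which gives the first inequality for small $\delta_0$. The second follows from the first and \eqref{key}.
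\end{proof}

\begin{proposition}\label{mono}
Let $\Phi$ and $\Psi$ be closed. Let $\varphi=\Phi+u$ be a closed solution of \eqref{mod} satisfying \eqref{close} on $[0,T]$. Then
\begin{equation}\label{decr}
\frac{d}{dt}\cF(u)\le-\tfrac12\|dN\|^2 .
\end{equation}
With $E=\|\Psi-\Theta(\Phi)\|^2+\|u(0)\|^2$, we have
\begin{equation}\label{L2}
\|u(T)\|^2+\int_0^T\big(\|dN\|^2+\|\tau\|^2\big)\,dt\le CE .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{convex} and Stokes' theorem,
\[
\frac{d}{dt}\cF(u)=\int_Md\xi\wedge N=-\int_M\xi\wedge dN=-\langle\xi,\ast dN\rangle_{L^2},
\]
and \eqref{decr} follows from Lemma \ref{coercive}. We have $\cF(0)=0$ and $N(0)=\Psi-\Theta(\Phi)$. So \eqref{conv} gives $\cF(u(0))\le2E$ and $\cF(u(T))\ge\frac18\|u(T)\|^2-2E$. Integrating \eqref{decr} and using Lemma \ref{coercive} again, we obtain \eqref{L2}.
\end{proof}

To solve \eqref{mod}, we extend it to forms that are not closed.

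\begin{lemma}\label{parab}
For any pair $(\Phi,\Psi)$, closed or not, the system $\partial_t\varphi=d\xi-d^\ast d\varphi$ has the form
\begin{equation}\label{system}
\partial_tu=\triangle u+\Div(A\nabla u+b)+\mathcal R(u)
\end{equation}
in the range \eqref{close}. Here $\mathcal R(u)$ is a contraction of $\Rm(\bar g)$ with $u$. The tensors $A$ and $b$ are smooth pointwise functions of $u,\bar\varphi,\Phi,\Psi,\nabla\Phi,\nabla\Psi$, and
\[
|A|\le C\delta,\qquad|b|\le C(|\nabla\Phi|+|\nabla\Psi|).
\]
If $\varphi(0)$ is closed and $|\varphi(0)-\bar\varphi|<\delta$, then \eqref{mod} has a closed solution for a short time.
\end{lemma}

\begin{proof}
By the chain rule, $\xi+d^\ast u$ is linear in $(\nabla u,\nabla\Phi,\nabla\Psi)$, with coefficients depending smoothly on $(u,\bar\varphi,\Phi,\Psi)$. To estimate the coefficient of $\nabla u$ at a point, we may take $\nabla\Phi=\nabla\Psi=0$ there. Then \eqref{dN} holds at that point, and \eqref{key} and Lemma \ref{convex} give
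\[
\xi=\ast dN+O(\delta|\nabla u|)=\ast d\ast u+O(\delta|\nabla u|)=-d^\ast u+O(\delta|\nabla u|).
\]
The system reads $\partial_tu=-\Delta u+d(\xi+d^\ast u)-d^\ast d\Phi$, so the Weitzenb\"ock formula gives \eqref{system}.

For small $\delta_0$ this quasilinear system is strongly parabolic, so it has a unique smooth solution for a short time. The form $d\varphi$ satisfies $\partial_td\varphi=-\Delta d\varphi$. It therefore vanishes if it vanishes initially, and then $\varphi$ solves \eqref{mod}.
\end{proof}

\section{Estimates for the modified flow}\label{sec4}

In this section $\bar\varphi$ is regular. The first lemma converts integral bounds into pointwise bounds.

\begin{lemma}\label{local}
Let $u$ solve \eqref{system} and satisfy \eqref{close} on $[0,t]$, where $t>0$. Put $\rho=\min\{\sqrt t,1\}$, and suppose that $\|\Phi\|_{C^3}+\|\Psi\|_{C^3}\le\Lambda$. Then
\begin{align}
\|\nabla^ku(t)\|_{C^0}&\le C_k\rho^{-k}\qquad(k\ge1),\label{a}\\
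\|u(t)\|_{C^0}^9&\le C\rho^{-7}v^{-1}\|u(t)\|^2,\label{b}\\
\|u(t)\|_{C^0}^9&\le C\big(\|u(0)\|_{C^0}^2+t\big)\qquad\text{if }t\le1.\label{c}
\end{align}
Here $C$ depends only on $\Lambda$. The constant $C_k$ depends only on $k$ and on the $C^{k+2}$ norms of $\bar\varphi,\Phi,\Psi$ in the charts $\iota_x$.
\end{lemma}

\begin{proof}
In the chart $\iota_x$ we have $|u|\le1$, and the system becomes
\begin{equation}\label{chart}
\partial_tu=\partial_i\big(a^{ij}(y,u)\partial_ju+b^i(y,u)\big)+c^j(y,u)\partial_ju+e(y,u).
\end{equation}
Here $|a^{ij}-\delta^{ij}{\rm Id}|\le C_\ast\delta_0$, where $C_\ast$ denotes absolute constants. The $C^{k+1}$ norms of the coefficients are controlled by the data listed for $C_k$.

We prove \eqref{a} by Campanato's perturbation argument. Rescale $B_\rho\times[t-\rho^2,t]$ to a unit cylinder. This does not increase the bounds on the coefficients. Caccioppoli's inequality bounds $\partial u$ in $L^2$ on smaller cylinders. For an interior backward parabolic cylinder $Q_s$ of radius $s$, put $D(s)=\int_{Q_s}|\partial u|^2$. Let $h$ solve the heat equation on $Q_s$ with the parabolic boundary values of $u$. Testing with $u-h$ and using Poincar\'e's inequality gives
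\[
\int_{Q_s}|\partial(u-h)|^2\le(C_\ast\delta_0^2+Cs^2)D(s)+Cs^9 .
\]
The interior estimate for $h$ then gives, for $0<\mu<\frac12$,
\[
D(\mu s)\le\big(C_\ast(\mu^9+\delta_0^2)+Cs^2\big)D(s)+Cs^9 .
\]
Choose $\mu$ and then $\delta_0$, both absolute, so that $C_\ast(\mu^9+\delta_0^2)\le\mu^8/4$. Iteration yields $D(s)\le Cs^8$.

By \eqref{chart} and Poincar\'e's inequality, the mean square oscillation of $u$ on $Q_{s/2}$ is at most $C(s^{-7}D(s)+s^2)\le Cs$. So $u$ is bounded in the parabolic H\"older space of exponent $\frac12$, and so are the coefficients of \eqref{chart}. The interior Schauder estimates for parabolic systems \cite{Sch96}, applied first in divergence form, now give \eqref{a}.

By \eqref{a} with $k=1$, we have $|u(\cdot,t)|\ge\frac12|u(0,t)|$ on a ball of radius $\rho|u(0,t)|/C$. Therefore
\begin{equation}\label{interp}
|u(0,t)|^9\le C\rho^{-7}\int_{B_\rho}|u(\cdot,t)|^2 .
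\end{equation}
Together with Lemma \ref{count}, this proves \eqref{b}.

For \eqref{c}, let $\zeta=e^{-|y|/\rho}\zeta_0$, where $\zeta_0$ is a fixed cutoff function supported in $B_2$ and equal to $1$ on $B_1$. Then $|\partial\zeta|\le\zeta/\rho+Ce^{-1/\rho}$. Testing \eqref{chart} with $\zeta^2u$ and absorbing the terms containing $\partial u$, we get
\[
\frac{d}{ds}\int\zeta^2|u(\cdot,s)|^2\le C\int|\partial\zeta|^2|u|^2+C\int\zeta^2\le C\rho^{-2}\int\zeta^2|u|^2+C\rho^7 .
\]
Gronwall's inequality on $[0,\rho^2]$ and \eqref{interp} give \eqref{c}.
\end{proof}

Estimates \eqref{a} and \eqref{c} give a uniform version of the $C^0$ smoothing in \cite{LL26}; compare \cite{Sim02} for the Ricci flow. We must also show that this smoothing increases $\cE$ by at most a fixed factor, however large $M$ is. The weight used below is borrowed from the $L^2$ estimate of Deruelle, Schulze and Simon \cite{DSS22} for the Ricci--DeTurck flow.

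\begin{proposition}\label{short}
For each $\delta\in(0,\delta_0]$ there are $\varepsilon_1\in(0,\delta)$, $t_1\in(0,1]$ and $C_1$, depending only on $\delta$, with the following property. If $\varphi_0$ is closed and $|\varphi_0-\bar\varphi|\le\varepsilon_1$, then the modified flow of the pair $(\bar\varphi,\bar\psi)$ starting at $\varphi_0$ exists on $[0,t_1]$. Its final value $\varphi_1$ satisfies $|\varphi_1-\bar\varphi|\le\delta$ and $\|\varphi_1\|_{C^3}\le C_1$. Moreover, there is a closed $4$-form $\Psi_1$ with
\begin{equation}\label{shortest}
\|\Psi_1-\Theta(\varphi_1)\|^2+v\,\|\Psi_1-\Theta(\varphi_1)\|_{C^3}^2+\int_0^{t_1}\|\tau\|^2dt\le C_1\cE(\varphi_0).
\end{equation}
\end{proposition}

\begin{proof}
Here $u=\varphi-\bar\varphi$. Choose $\varepsilon_1$ and $t_1$ so that \eqref{c} gives $|u|\le\delta/2$ for $t\le t_1$, as long as $|u|<\delta$. By \eqref{a} and Lemma \ref{parab}, the solution then exists on $[0,t_1]$. On $[t_1/2,t_1]$ it is bounded in $C^8$ in terms of $\delta$.

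Let $\hat\psi(0)$ be the $g_{\varphi_0}$-harmonic part of $\Theta(\varphi_0)$, which attains the infimum defining $\cE(\varphi_0)$. Evolve it by the linear equation
\[
\partial_t\hat\psi=-\Delta_\varphi\hat\psi+\mathcal L_V\hat\psi .
\]
Since $d$ commutes with both operators on the right, $\hat\psi$ stays closed. Put $\chi=\hat\psi-\psi$, so that $\tau=\ast_\varphi d\chi$. By \eqref{psi}, $\chi$ solves the homogeneous linear system
\begin{equation}\label{chi}
\partial_t\chi=-\Delta_\varphi\chi+\mathcal L_V\chi-\tfrac13\langle\tau,\ast_\varphi d\chi\rangle_\varphi\,\psi .
\end{equation}

In the following computation $C$ is absolute. Let $m=1+|\nabla u|$. Then $|{\ast_\varphi}-\ast|\le C\delta$ and $|\nabla{\ast_\varphi}|+|V|+|\tau|\le Cm$. In $d_\varphi^\ast d\chi$ we move the outer Hodge star under the derivative, and in $\mathcal L_V\chi$ we use Cartan's formula. This puts \eqref{chi} in the form
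\begin{gather*}
\partial_t\chi=\triangle\chi+\Div P+G,\\
|P|\le C(\delta|\nabla\chi|+m|\chi|),\qquad|G|\le C(m|\nabla\chi|+|\chi|).
\end{gather*}
Let $w=1+\delta^{-1}|u|^2$, so that $1\le w\le2$ and $|\nabla w|\le2|\nabla u|$. Integration by parts and Young's inequality give
\[
2\int_Mw\langle\chi,\partial_t\chi\rangle\le-\tfrac32\|\nabla\chi\|^2+C\int_Mm^2|\chi|^2 .
\]
Testing \eqref{system} with $2\delta^{-1}|\chi|^2u$ and using $|u|\le\delta$ gives
\[
\int_M|\chi|^2\partial_tw\le-\frac1\delta\int_M|\nabla u|^2|\chi|^2+\frac C\delta\|\chi\|^2+C\int_Mm|\chi||\nabla\chi| .
\]
We add these inequalities and apply Young's inequality to the last term. For small $\delta_0$, the negative term with coefficient $\delta^{-1}$ absorbs all other multiples of $\int|\nabla u|^2|\chi|^2$. Hence
\[
\frac{d}{dt}\int_Mw|\chi|^2+\|\nabla\chi\|^2\le\frac C\delta\|\chi\|^2 .
\]
Since $|\tau|\le C|\nabla\chi|$, Gronwall's inequality yields
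\[
\sup_{[0,t_1]}\|\chi\|^2+\int_0^{t_1}\|\tau\|^2dt\le C(\delta)\cE(\varphi_0).
\]

On $[t_1/2,t_1]$ the coefficients of \eqref{chi} are bounded in $C^6$. The interior estimates for linear parabolic systems and Lemma \ref{count} give
\[
\|\chi(t_1)\|^2_{C^3}\le C(\delta)\,v^{-1}\sup_{[0,t_1]}\|\chi\|^2 .
\]
So \eqref{shortest} holds with $\Psi_1=\hat\psi(t_1)$.
\end{proof}

\section{Main Theorem}\label{sec5}

We first prove convergence for the modified flow of a closed pair.

\begin{proposition}\label{long}
For $\delta\in(0,\delta_0]$ and $\Lambda>0$ there is $\varepsilon_2=\varepsilon_2(\delta,\Lambda)>0$ with the following property. Let $\bar\varphi$ be regular, and let $\Phi,\Psi$ be closed forms with
\[
|\Phi-\bar\varphi|\le\delta/2,\qquad|\Psi-\bar\psi|\le\delta,\qquad\|\Phi\|_{C^3}+\|\Psi\|_{C^3}\le\Lambda .
\]
Let $u_0$ be an exact $3$-form with $|u_0|\le\varepsilon_2$, and suppose that
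\[
E=\|\Psi-\Theta(\Phi)\|^2+\|u_0\|^2\le\varepsilon_2v .
\]
Then the modified flow of $(\Phi,\Psi)$ starting at $\Phi+u_0$ exists for all time, with $|u|\le\delta/2$ and $\int_0^\infty\|\tau\|^2dt\le CE$. In every $C^k$, it converges exponentially to a torsion-free $G_2$-structure and $V$ decays exponentially. If $\Psi=\Theta(\Phi)$, the limit is $\Phi$.
\end{proposition}

\begin{proof}
\emph{Existence.} Let $[0,T)$ be the maximal interval on which the solution exists and $|u|<\delta/2$. Then \eqref{close} holds there. By \eqref{c}, there is $t_2=t_2(\delta,\Lambda)\in(0,1]$ such that $|u|\le\delta/4$ for $t\le t_2$, provided $\varepsilon_2$ is small. For $t_2\le t<T$, estimates \eqref{b} and \eqref{L2} give
\[
\|u(t)\|_{C^0}^9\le Ct_2^{-7/2}v^{-1}E\le Ct_2^{-7/2}\varepsilon_2 .
\]
After decreasing $\varepsilon_2$, we have $|u|\le\delta/4$ on all of $[0,T)$. If $T$ were finite, \eqref{a} would give a smooth limit at time $T$, and Lemma \ref{parab} would extend the solution. Hence $T=\infty$, and every $C^k$ norm of $u$ is bounded in time. The bound on $\tau$ is part of \eqref{L2}.

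\emph{Convergence.} By \eqref{L2} there are $t_j\to\infty$ with $\|dN(u(t_j))\|\to0$. A subsequence of $u(t_j)$ converges smoothly to an exact form $u_\infty$ with $dN(u_\infty)=0$. By Lemma \ref{coercive}, $\Phi+u_\infty$ is torsion-free and its vector field $V$ vanishes.

Let $\lambda>0$ be the first eigenvalue of $\Delta$ on exact $3$-forms. Write $u-u_\infty=d\beta$ with $\|\beta\|\le\lambda^{-1/2}\|u-u_\infty\|$. Apply \eqref{conv} at $u_\infty$ and at $u$, and integrate by parts. This gives
\[
\tfrac14\|u-u_\infty\|^2\le\cF(u)-\cF(u_\infty)\le\int_Md\beta\wedge N(u)\le\lambda^{-1/2}\|u-u_\infty\|\,\|dN(u)\| .
\]
It follows that $\cF(u)-\cF(u_\infty)\le4\lambda^{-1}\|dN(u)\|^2$. By \eqref{decr}, $\cF(u)-\cF(u_\infty)$ decays exponentially, and hence so does $\|u-u_\infty\|$. Interpolation with \eqref{a} gives exponential decay of $u-u_\infty$, and so of $V$, in every $C^k$. The eigenvalue $\lambda$ affects only the rate.

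The last display holds for every exact $u$ allowed by \eqref{close}. If $\Psi=\Theta(\Phi)$, then $N(0)=0$, and taking $u=0$ gives $u_\infty=0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Put $\delta=\min\{\delta_0,\eta/4\}$. Choose $\delta'\le\delta/2$ such that $|\varphi-\bar\varphi|\le\delta'$ implies $|\Theta(\varphi)-\bar\psi|\le\delta/2$. Let $\varepsilon_1,t_1,C_1$ be the constants of Proposition \ref{short} for $\delta'$.

Apply Lemma \ref{smooth} with $\varepsilon'=\varepsilon_1/4$, replace $\bar\varphi$ by $\varphi'$, and multiply $\varphi'$ and $\varphi_0$ by $(cr)^{-3}$. The flow \eqref{flow} is invariant under parabolic rescaling, and the $C^0$ norms in the theorem change by a factor of at most $2$. So for $\varepsilon\le\varepsilon_1/4$ we may assume that $\bar\varphi$ is regular and
\[
|\varphi_0-\bar\varphi|\le\varepsilon_1,\qquad\cE(\varphi_0)\le c^{-8}\varepsilon v .
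\]
All constants chosen so far depend only on $\eta$.

On $[0,t_1]$ we run the modified flow of $(\bar\varphi,\bar\psi)$ from $\varphi_0$. Proposition \ref{short} provides closed forms $\Phi=\varphi_1$ and $\Psi=\Psi_1$. If $C_1c^{-8}\varepsilon\le\delta^2/4$, then \eqref{shortest} shows that they satisfy the pointwise hypotheses of Proposition \ref{long}, with $\Lambda$ depending only on $\eta$. We also require $C_1c^{-8}\varepsilon\le\varepsilon_2(\delta,\Lambda)$. Then Proposition \ref{long} applies with $u_0=0$, and on $[t_1,\infty)$ we run the modified flow of $(\Phi,\Psi)$ from $\varphi_1$.

Let $\tilde\varphi(t)$, $t\ge0$, be the resulting path, and let $\tilde\varphi_\infty$ be its torsion-free limit. Then $|\tilde\varphi_\infty-\varphi_0|\le\delta+\varepsilon_1\le\eta/2$.

Solve $\partial_t\sigma_t=-V\circ\sigma_t$ with $\sigma_0={\rm id}$ on the two time intervals in turn. The path $\varphi(t)=\sigma_t^\ast\tilde\varphi(t)$ is continuous and solves \eqref{flow} on each interval. Its one-sided time derivatives at $t_1$ are determined by the equation, so it is smooth. By uniqueness \cite{BX11}, it is the Laplacian flow from $\varphi_0$.

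Since $V$ decays exponentially in every $C^k$, Gronwall's inequality bounds all derivatives of $\sigma_t$ and $\sigma_t^{-1}$. So $\sigma_t$ converges exponentially to a diffeomorphism $\sigma_\infty$ isotopic to the identity. Hence $\varphi(t)$ converges exponentially to $\varphi_\infty=\sigma_\infty^\ast\tilde\varphi_\infty$, and we take $\sigma=\sigma_\infty^{-1}$. Finally, by \eqref{psi}, \eqref{shortest} and Proposition \ref{long},
\[
\cH(\varphi_\infty)-\cH(\varphi_0)\le C\int_0^\infty\|\tau(\tilde\varphi(t))\|^2dt\le C\cE(\varphi_0).\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Corollaries \ref{intrinsic} and \ref{joyce}]
The scalar curvature identity in Section \ref{sec2} shows that a closed $G_2$-structure with $|\Rm|\le r^{-2}$ has covariant derivative at most $C_0/r$, where $C_0\ge1$ is absolute. By the Bishop--Gromov inequality, $v_{r/C_0}\ge v_r/C$. Corollary \ref{intrinsic} is therefore Theorem \ref{main} with $\eta=1$ and $\bar\varphi=\varphi_0$, at the scale $r/C_0$.

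Under \eqref{J1}, volume comparison gives $v_r\ge c(K)s^7$ for $r=s/\sqrt K$. Since $\cE(\varphi)\le\kappa^2s^7$, the first part of Corollary \ref{joyce} follows. The structures in \cite{Joy96,Joy00,JK21} satisfy \eqref{J1} and the $L^2$ bound in \eqref{J2} for some $a>0$, where $s$ is the gluing parameter. On a twisted connected sum with neck length $L$, \eqref{J1} holds with $s=1$ uniformly in $L$. Gluing the closed $4$-forms of the two halves gives a form $\chi$ that is exponentially small in $L$ \cite{Kov03,CHNP15}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{stable}]
The metric $\bar g$ is Ricci-flat, so $|\nabla^k\Rm|\le C_kr^{-k-2}$. Since $\bar\varphi$ is parallel, normal coordinates show that $(cr)^{-3}\bar\varphi$ is regular for an absolute $c>0$. After rescaling and using the Bishop--Gromov inequality, we may assume that $\bar\varphi$ is regular and $\|d\beta\|^2\le C\varepsilon v$. Take $(\Phi,\Psi)=(\bar\varphi,\bar\psi)$ and $u_0=d\beta$. If $M$ is compact, the theorem follows from Proposition \ref{long} and the convergence of $\sigma_t$ shown above.

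Suppose that $M$ is not compact. Its injectivity radius is positive \cite{CGT82}, so it has bounded geometry. The system \eqref{system} is uniformly strongly parabolic, and here $b=0$. The usual energy method therefore gives a short-time solution that is smooth in time with values in every Sobolev space $H^k(M)$. We may regard \eqref{system} as a homogeneous linear system for $u$. So the $H^k$ norms remain bounded on any finite interval on which all $C^k$ norms are bounded.

The forms $f,\alpha,N,\xi$ lie in every $H^k$, and the integrand of $\cF$ is $O(|u|^2)$. Hence all integrations by parts in Section \ref{sec3} remain valid. Lemmas \ref{count} and \ref{local} are local. The existence part of the proof of Proposition \ref{long} thus applies unchanged. It gives a solution for all time, bounded in every $C^k$, with $\int_0^\infty\|dN\|^2dt<\infty$.

We have $u(t)=d\beta(t)$, where $\beta(t)=\beta+\int_0^t\xi\,ds$. Lemma \ref{coercive} and the Cauchy--Schwarz inequality give $\|\beta(t)\|=O(\sqrt t)$ as $t\to\infty$. Choose $t_j\to\infty$ with $t_j\|dN(u(t_j))\|^2\to0$. Since $\cF(0)=0$ and $N(0)=0$, \eqref{conv} gives
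\[
\tfrac14\|u\|^2\le\cF(u)\le\int_Mu\wedge N(u)\le\|\beta(t)\|\,\|dN(u)\| .
\]
The right side tends to zero along $t_j$, and $\cF(u)$ is nonincreasing. So $u\to0$ in $L^2$. By \eqref{b}, \eqref{a} and interpolation, $u\to0$ in every $C^k$. The vector field $V$ is bounded, so the diffeomorphisms $\sigma_t$ exist for all time, and $\sigma_t^\ast(\bar\varphi+u)$ is the required solution of \eqref{flow}.
\end{proof}

\begin{remark}\label{sharp}
Let $M$ be Fern\'andez's compact nilmanifold \cite{Fer87}. It has a coframe with $de^6=e^{12}$, $de^7=e^{13}$ and $de^i=0$ for $i\le5$, in which the expression for $\phi$ defines a closed $G_2$-structure $\varphi$. Its fundamental group is not virtually abelian. Hence $M$ has no Ricci-flat metric, and no torsion-free $G_2$-structure.

The structures $s^3\varphi$ satisfy \eqref{J1} with a fixed $K$, and $\cE(s^3\varphi)=s^7\cE(\varphi)$. So in Corollary \ref{joyce} the constant $\kappa$ cannot be arbitrary, and the exponent $\frac72$ cannot be lowered as $s\to0$.

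Now instead replace $e^1$ by $e^1/s$ in $\varphi$, and let $s\to0$. These structures are closed, and their structure constants in an orthonormal frame are $O(s)$. The volume is $O(1/s)$. The injectivity radius is bounded below, because it tends to infinity on the universal cover and no loop becomes shorter. Moreover
\[
|\Rm|=O(s^2),\qquad|\nabla^k\tau|=O(s^{k+1}),\qquad\|\tau\|_{L^2}^2=O(s).
\]
Thus, even with uniformly bounded geometry, smallness of the torsion itself in $C^k$ and $L^2$ cannot replace the condition on $\cE$ in \eqref{hyp}.
\end{remark}

\end{document}
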